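# Sharp boundary behaviour in Hardy and Bergman spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p>2$, functions in the Hardy space $\mathcal H^p$ of Dirichlet series have a positive fractional derivative on the critical line, and we find the optimal order. For $p=4$ it is one quarter of the Erdős multiplication table constant. We also bound the horizontal variation in $L^p$, which strengthens the recent local embedding theorem and gives a short independent proof of it. For $0<p<2$, the best local embedding constant for polynomials of length $N$ is $\exp(\Theta((\log\log N)^{1/3}))$. We settle the local embedding problem for the Bergman spaces $\mathcal B^p$ and $\mathcal A^p_\alpha$ of Bailleul and Lefèvre, and show that the Blaschke condition describes the bounded zero sequences of $\mathcal H^p$ only when $p=2$.

## 1. Introduction

The letter $\ell$ always denotes a prime. A Dirichlet polynomial $f$ can be written as $f(s)=F(w(s))$, where $w(s)=(\ell^{-s})_\ell$ and $F$ is a polynomial in variables $z_\ell$. For $0<p<\infty$, the space $\mathcal H^p$ is the completion of the Dirichlet polynomials under $\|f\|_p=\|F\|_{L^p(\mathbb T^\infty)}$ [HLS, Ba]. Bailleul and Lefèvre [BL] introduced Bergman spaces with the norms
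$$\|f\|_{\mathcal B^p}=\|F\|_{L^p(\mathbb D^\infty)},\qquad \|f\|_{\mathcal A^p_\alpha}^p=c_\alpha\int_0^\infty\|f(\sigma+\cdot)\|_p^p\,\sigma^\alpha e^{-2\sigma}d\sigma\quad(\alpha>-1).$$
They showed that point evaluations on $\operatorname{Re}s>1/2$ obey the same growth bounds as in the classical Bergman spaces. The basic question is how far this resemblance to the classical spaces goes. Its best known instance is the local embedding inequality
$$\int_0^1|f(\tfrac12+it)|^p\,dt\le C\|f\|_p^p. \tag{1.1}$$

### Previous results

Inequality (1.1) holds for $p=2$ [HLS], and hence for even $p$. Chen, Fang, Guo, Hou, Shao and Zhou [C+] recently proved it for all $p>2$, using Gaussian replacement and a critical branching random walk.

For $p<2$, let $C_p(N)$ be the best constant in (1.1) for $f=\sum_{n\le N}a_nn^{-s}$. Harper's theorem [H] gives $C_p(N)\gtrsim(\log\log N)^{p/4}$. The upper bounds known to us are powers of $\log N$, such as those coming from the Bergman embeddings in [BB]. Allu and Mondal [AM] deduced from Harper's theorem that $\mathcal H^p$ is not locally contained in the Nevanlinna class.

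The local Bergman embeddings are known for $p=2$ [O], and hence for even $p$. For $\mathcal A^p_\alpha$ with $p>2$ they follow from [C+]. Seip [S] proved that some nonzero function in $\mathcal H^2$ vanishes on a given bounded sequence if and only if that sequence satisfies the Blaschke condition.

### New results

Put
$$[f]_{\tau,r}^r=\int_0^1\!\!\int_0^1|f'(\tfrac12+\sigma+it)|^r\sigma^{r(1-\tau)-1}\,dt\,d\sigma .$$
For $0<\tau<1$ this is the local analytic Besov seminorm, which measures $\tau$ derivatives of the boundary function in $L^r$. For $p>2$ and $0<\theta<1$ define
$$\frac1{r_\theta}=\frac{1-\theta}2+\frac\theta p,\qquad \gamma_\theta=\Big(\frac12\Big)^{1-\theta}\Big(\frac1p\Big)^{\theta},\qquad \kappa_\theta=\frac1{r_\theta}-\gamma_\theta .$$
Thus $\kappa_\theta>0$ is the gap between an arithmetic and a geometric mean. It is strictly concave in $\theta$. Let $\theta_*\in(0,1)$ be its maximum point.

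**Theorem 1.** *Let $2<p<\infty$.*

*(a) For $0<\theta<1$ and $f\in\mathcal H^p$,*
$$[f]_{\kappa_\theta,r_\theta}\le C_{p,\theta}\,\|f\|_2^{1-\theta}\|f\|_p^\theta .$$

*(b) Let $1\le r<p$. The supremum of those $\tau$ for which $[f]_{\tau,r}\lesssim\|f\|_p$ on $\mathcal H^p$ equals $\kappa_\theta$ if $r=r_\theta$ with $\theta\ge\theta_*$. If $r\le r_{\theta_*}$, in particular if $r=2$, it equals*
$$\kappa_{\theta_*}=\frac1p\,Q\Big(\frac{p/2-1}{\log(p/2)}\Big),\qquad Q(x)=x\log x-x+1 .$$

For $p=4$ the last number is $\delta/4$, where $\delta=1-\frac{1+\log\log2}{\log2}=0.08607\ldots$ is the exponent in the multiplication table problem [F1]. For $p=2k$, the number $p\kappa_{\theta_*}$ is the exponent for the $k$-dimensional table [K].

**Theorem 2.** *For $2<p<\infty$ and $f\in\mathcal H^p$,*
$$\int_0^1\Big(\int_{1/2}^\infty|f'(\sigma+it)|\,d\sigma\Big)^pdt\le C_p\|f\|_p^p .$$

Since $|f(+\infty)|\le\|f\|_p$, this contains (1.1) for $p>2$. The proof does not use the results of [C+].

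Let $K_p(\sigma)$ be the best constant in $\int_0^1|f(\frac12+\sigma+it)|^pdt\le K\|f\|_p^p$ on $\mathcal H^p$.

**Theorem 3.** *Let $0<p<2$. For large $N$ and small $\sigma>0$,*
$$\log C_p(N)\asymp_p(\log\log N)^{1/3},\qquad \log K_p(\sigma)\asymp_p\big(\log(1/\sigma)\big)^{1/3}.$$

**Theorem 4.** *Let $0<p<\infty$ and $\alpha>-1$.*

*(a) For every $f\in\mathcal B^p$,*
$$\int_0^1\!\!\int_0^1|f(\tfrac12+\sigma+it)|^p\,dt\,d\sigma\le C_p\|f\|_{\mathcal B^p}^p.$$

*(b) The inequality*
$$\int_0^1\!\!\int_0^1|f(\tfrac12+\sigma+it)|^p\sigma^{\alpha'}dt\,d\sigma\lesssim\|f\|_{\mathcal A_\alpha^p}^p$$
*holds for every $\alpha'>\alpha$. It holds for $\alpha'=\alpha$ if and only if $p\ge2$.*

**Theorem 5.** *(a) There is a bounded Blaschke sequence in $\operatorname{Re}s>1/2$ on which no nonzero function in $\bigcup_{p>2}\mathcal H^p$ vanishes.*

*(b) For $0<p<2$, there is a nonzero $f\in\mathcal H^p$ whose zeros in a bounded set violate the Blaschke condition.*

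Part (b) answers Problem 2.3 of [SS]. We do not determine the constants in Theorem 3, or whether the supremum in Theorem 1(b) is attained when $r<r_{\theta_*}$.

There are two main ideas. For $p>2$ we fix $F$ and interpolate in a complex dilation parameter $\rho$, evaluating $F$ at $\rho w(s)$. This is an analytic counterpart of counting prime factors in Erdős's multiplication table argument. For general $p$ we use a Jensen inequality on circularly invariant sets, which reduces embedding estimates to probability estimates that do not involve $F$.

## 2. Preliminaries

Implied constants may depend on fixed exponents. Upper bounds need only be proved for Dirichlet polynomials, by density and Fatou's lemma. We write $\mathbb E$ for integration over $\mathbb T^\infty$. The symbols $\varepsilon_t$ denote auxiliary independent variables, uniform on $\mathbb T$. Subharmonicity gives $\mathbb E_\varepsilon|a+\varepsilon b|^r\ge|b|^r$ for $r>0$.

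Put $L=\log2$. Let $\mathcal D_n$ be the set of dyadic subintervals of $[0,1)$ of length $2^{-n}$. Divide the primes into the nonempty blocks
$$P_n=\{\ell:2^{n-1}<\log\ell\le2^n\},\qquad n\ge0.$$
We write $P_{\le n}$, $P_{(m,n]}$ and so on for unions of blocks. Mertens' estimates give
$$\sum_{P_{\le n}}\frac1\ell=nL+c_0+o(1),\qquad\sum_{P_{\le n}}\frac{(\log\ell)^j}\ell\lesssim2^{jn}\quad(j=1,2).$$
Hence
$$\sum_{P_{\le n}}\ell^{-1-z}=nL+O(1)\qquad(|z|\lesssim2^{-n}). \tag{2.1}$$
The prime number theorem with its classical error term and partial summation give
$$\Big|\sum_{P_{(m,n]}}\ell^{-1-\sigma-iu}\Big|\lesssim\frac1{2^m|u|}\qquad(\sigma\ge0,\ 0<|u|\le1). \tag{2.2}$$
Since $\zeta$ has no zeros on $\operatorname{Re}z\geq1$,
$$\sum_\ell\ell^{-z}+\log(z-1)\ \text{ extends analytically to a neighbourhood of }\operatorname{Re}z\ge1. \tag{2.3}$$
We also use the point estimate of Cole and Gamelin [CG]: for $q>0$ and $a$ in a polydisc,
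$$|F(a)|^q\prod_\ell(1-|a_\ell|^2)\le\|F\|_q^q. \tag{2.4}$$

An entire function $D$ has *level $n$* if it depends only on the variables of $P_{\le n}$ and vanishes when all variables of $P_n$ vanish. Put $D_\sigma(z)=D((\ell^{-\sigma}z_\ell)_\ell)$. If $D$ has level $n$, then
$$\|D_\sigma\|_q\le e^{-\sigma2^{n-1}}\|D\|_q\qquad(\sigma\ge0,\ q>0). \tag{2.5}$$
Indeed, integral means increase with each radius, and $\rho\mapsto D(x,\rho y)/\rho$ is entire, where $y$ denotes the variables of $P_n$.

## 3. Proofs of Theorems 1(a) and 2

Fix $p>2$ and $\theta\in(0,1)$, and drop the subscript from $r,\gamma,\kappa$. For $I\in\mathcal D_n$ let
$$R_I=\{\tfrac12+x+iy:\ |x|\le2^{-n-2},\ \operatorname{dist}(y,I)\le2^{-n-2}\},$$
and let $s_I\in R_I$ be arbitrary.

For complex $\rho$ with $|\rho|^2\le p/2$, put $\rho_\ell=\rho$ if $\ell>p^2$ and $\rho_\ell=1$ otherwise. Let $w_\rho(s)=(\rho_\ell\ell^{-s})_\ell$. For $\ell\in P_{\le n}$, the $\ell$-th coordinate of $w_\rho(s_I)$ has modulus at most $2^{-1/4}$ and is $O(\ell^{-1/2})$.

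**Lemma 6.** *If $H$ is a polynomial in the variables of $P_n$ and $H(0)=0$, then*
$$\sum_{I\in\mathcal D_n}|H(w_\rho(s_I))|^2\lesssim\|H\|_2^2 .$$

*Proof.* Define $b_k\ge0$ by
$$\sum_k b_kk^{-z}=\prod_{\ell\in P_n}(1-|\rho_\ell|^2\ell^{-z})^{-1}-1.$$
By duality it suffices to prove
$$\sum_kb_k\Big|\sum_Ic_Ik^{-s_I}\Big|^2\lesssim\sum_I|c_I|^2.$$
We may increase the $b_k$. Put $\eta=2^{-n}$. For $\ell\in P_n$ we have $\eta^2(\log\ell)^2\ell^{-\eta}\ge1/(4e)$. So the $b_k$ are majorized by the Dirichlet coefficients of $e^{B(z)}-1$, where
$$B(z)=2ep\,\eta^2\sum_\ell(\log\ell)^2\ell^{-z-\eta}+\sum_{\ell\in P_n}\sum_{j\ge2}\frac{(|\rho_\ell|^2\ell^{-z})^j}j .$$

Let $I,J$ be the $i$-th and $i'$-th intervals of $\mathcal D_n$, and let $z=s_I+\bar s_J$. Then $\operatorname{Re}(z+\eta-1)\ge\eta/2$ and $|z+\eta-1|\gtrsim\eta(1+|i-i'|)$. Differentiating (2.3) twice shows that the first term of $B(z)$ is $O((1+|i-i'|)^{-2})$. The second is $O(\sum_{P_n}\ell^{-2})=O(4^{-n})$. Hence
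$$|e^{B(s_I+\bar s_J)}-1|\lesssim(1+|i-i'|)^{-2},$$
and Schur's test finishes the proof. ∎

The gain in smoothness comes from the next lemma.

**Lemma 7.** *Let $0\le m\le n$, and let $H$ be a polynomial of level $n$ in the variables of $P_{[m,n]}$. Then*
$$\Big(\sum_{I\in\mathcal D_n}|H(w(s_I))|^r\Big)^{1/r}\lesssim2^{\gamma(n-m)}\|H\|_2^{1-\theta}\|H\|_p^\theta .$$

*Proof.* Let $q\in\{2,p\}$. Write $H=H(x,y)$, where $y$ denotes the variables of $P_n$, and let $y_I$ be the corresponding part of $w_\rho(s_I)$. By (2.4) and (2.1),
$$|H(w_\rho(s_I))|^q\lesssim2^{|\rho|^2(n-m)}\,\mathbb E_x|H(x,y_I)|^q .$$
Since $q\ge2$, Lemma 6 gives
$$\sum_I|H(x,y_I)|^q\lesssim\|H(x,\cdot)\|_2^q\le\|H(x,\cdot)\|_q^q.$$
Therefore
$$\Big(\sum_I|H(w_\rho(s_I))|^q\Big)^{1/q}\lesssim2^{|\rho|^2(n-m)/q}\|H\|_q. \tag{3.1}$$

Put $\varrho_0=\sqrt{2\gamma}$ and $\varrho_1=\sqrt{p\gamma}\le\sqrt{p/2}$, so that $\varrho_0^{1-\theta}\varrho_1^\theta=1$. Set $\rho=\varrho_0^{1-z}\varrho_1^z$. The vector $(H(w_\rho(s_I)))_I$ is then a bounded analytic function on $0\le\operatorname{Re}z\le1$. Use (3.1) with $q=2$ on the left edge and $q=p$ on the right edge. On both edges the factor is $2^{\gamma(n-m)}$. The three lines theorem for sequence spaces, as in the Riesz–Thorin theorem, gives the claim at $z=\theta$. ∎

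For a polynomial $D$ of level $n$ define the step function
$$D^*=\sum_{I\in\mathcal D_n}\mathbf 1_I\max_{s\in R_I}|D(w(s))|$$
on $[0,1)$. Let $\Pi_m$ denote averaging over the intervals of $\mathcal D_m$.

**Lemma 8.** *For $0\le m\le n$,*
$$\|D^*\|_{L^r}\lesssim2^{-\kappa n}\|D\|_2^{1-\theta}\|D\|_p^\theta,\qquad\|\Pi_mD^*\|_{L^p}\lesssim2^{-\kappa(n-m)}\|D\|_p .$$

*Proof.* Choose each $s_I$ to attain the maximum. The first bound is Lemma 7 with $m=0$.

For the second, write $D=D(x,y)$ and $w(s_I)=(x_I,y_I)$, where now $x$ denotes the variables of $P_{<m}$. For $J\in\mathcal D_m$ choose $t_J\in J$ and put
$$k_J(x)=\exp\Big(\sum_{P_{<m}}x_\ell\ell^{-1/2+it_J}\Big).$$
Since $\mathbb E|e^{az_\ell}|^2\le e^{|a|^2}$, we have $\|k_J\|_2^2\lesssim2^m$. By (2.1), $|k_J(x_I)|\asymp2^m$ for $I\subset J$.

Let $\beta=1-r/p$. Applying (2.4) with exponent $r$ to $D(\cdot,y_I)k_J^{2\beta/r}$ gives
$$2^{2m\beta}|D(w(s_I))|^r\lesssim2^m\,\mathbb E_x\big[|D(x,y_I)|^r|k_J(x)|^{2\beta}\big]\qquad(I\subset J).$$
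Put $S_J(x)=\sum_{I\subset J}|D(x,y_I)|^r$. Summing over $I\subset J$ and using Hölder's inequality,
$$\sum_{I\subset J}|D(w(s_I))|^r\lesssim2^{mr/p}\big(\mathbb E_xS_J^{p/r}\big)^{r/p}.$$
Consequently
$$\|\Pi_mD^*\|_{L^p}^p\le2^{-m}\sum_J\Big(2^{m-n}\sum_{I\subset J}|D(w(s_I))|^r\Big)^{p/r}\lesssim2^{(m-n)p/r}\,\mathbb E_x\Big(\sum_JS_J\Big)^{p/r}.$$
By Lemma 7 applied to $D(x,\cdot)$, the last expectation is $O(2^{\gamma p(n-m)}\|D\|_p^p)$. ∎

Now write $F=F(0)+\sum_nD_n$ with $D_n$ of level $n$, and put $d_n(s)=D_n(w(s))$. The $D_n$ are martingale differences. Interpolation between $L^2$ and $L^\infty$ therefore gives
$$\sum_n\|D_n\|_q^q\lesssim\|F\|_q^q\qquad(2\le q<\infty). \tag{3.2}$$
Cauchy's estimate gives
$$|d_n'(\tfrac12+\sigma+it)|\le2^{n+2}(D_{n,\sigma})^*(t)\qquad(\sigma\ge0,\ 0\le t<1). \tag{3.3}$$

**Proof of Theorem 1(a).** Put $b_n=\|D_n\|_2^{1-\theta}\|D_n\|_p^\theta$ and $\psi(x)=x^{1-\kappa}e^{-x/2}$. By (3.3), Lemma 8 and (2.5),
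$$\sigma^{1-\kappa}\|f'(\tfrac12+\sigma+i\,\cdot)\|_{L^r(0,1)}\lesssim\sum_n\psi(2^n\sigma)\,b_n. \tag{3.4}$$
Both $\sup_\sigma\sum_n\psi(2^n\sigma)$ and $\int_0^\infty\psi(x)\,dx/x$ are finite. Hence $[f]_{\kappa,r}^r\lesssim\sum b_n^r$. Hölder's inequality and (3.2) bound this by a constant times $\|F\|_2^{(1-\theta)r}\|F\|_p^{\theta r}$. ∎

**Proof of Theorem 2.** Put $g_n=2^n\int_0^\infty(D_{n,\sigma})^*d\sigma$, which is constant on the intervals of $\mathcal D_n$. By (3.3) it suffices to bound $G=\sum g_n$ in $L^p$. Minkowski's inequality, Lemma 8 and (2.5) give
$$\|\Pi_mg_n\|_{L^p}\lesssim2^{-\kappa(n-m)}\|D_n\|_p\qquad(m\le n).$$
Put $T_m=\Pi_m\sum_{n\ge m}g_n$. Young's inequality and (3.2) give $\sum_m\|T_m\|_{L^p}^p\lesssim\|F\|_p^p$.

We finish with the classical Garsia–Neveu argument. Let $G_m=\sum_{n\le m}g_n$ and $G_{-1}=0$. Then
$$G^p\le p\sum_ng_nG_n^{p-1}=p\sum_m(G_m^{p-1}-G_{m-1}^{p-1})\sum_{n\ge m}g_n .$$
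The bracket is nonnegative and constant on the intervals of $\mathcal D_m$. After integration we may thus replace the inner sum by $T_m$, which gives $\int G^p\le p\int G^{p-1}\sup_mT_m$. Hence
$$\|G\|_{L^p}\le p\,\|\sup_mT_m\|_{L^p}\lesssim\|F\|_p.\qquad∎$$

## 4. Proof of Theorem 1(b)

If $r\le r_{\theta_*}$ and $\tau<\kappa_{\theta_*}$, Hölder's inequality gives $[f]_{\tau,r}\lesssim[f]_{\kappa_{\theta_*},r_{\theta_*}}$. With part (a), this shows that the supremum is at least the stated value.

For the converse we use integers whose prime factors are spread evenly over the blocks, as in Ford's work on product sets [F2]. The moment bound below is modelled on the Kahane–Peyrière criterion for cascades [KP].

**Parameters.** Put $q=p/2$. Then $2\kappa_\theta=1-\theta(1-1/q)-q^{-\theta}$, so
$$q^{-\theta_*}=\mu_*:=\frac{q-1}{q\log q},\qquad\kappa_{\theta_*}=\tfrac12Q(\mu_*)=\tfrac1pQ(q\mu_*).$$
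Fix $\theta\in[\theta_*,1)$, put $d=q^{-\theta}/\mu_*\in(0,1]$, and fix $0<\mu<q^{-\theta}$. For a large integer $M$ let
$$k=\lfloor\mu ML\rfloor,\qquad b=\lceil2^{dM}\rceil.$$
Let $n=KM$ with $K\to\infty$. In this section the constants in $\lesssim$ may depend on $M$, but not on $K$. Let $\nu$ be the uniform probability measure on
$$T=\Big\{2^{-n-1}+\sum_{j=1}^Ke_j2^{-jM}:\ e_j\in\{0,\dots,b-1\}\Big\}.$$
Thus $\nu(J)\le b^{-j}$ for $J\in\mathcal D_{jM}$ and $j\le K$. Define
$$X_j(t)=\sum_{P_{((j-1)M,\,jM]}}z_\ell\ell^{-1/2+it},\qquad c_j=\mathbb E|X_j(t)|^{2k},\qquad Y_j(t)=|X_j(t)|^{2k}/c_j.$$

The law of $X_j(t)$ does not depend on $t$. As $j\to\infty$ it converges, with all moments, to a complex Gaussian law of variance $ML$. Hence $c_j\to k!(ML)^k$ and
$$\mathbb EY_j^q\to\frac{\Gamma(kq+1)}{(k!)^q}=\exp\big(kq\log q+O(\log M)\big).$$
Since $\mu q\log q<d(q-1)$, this limit is smaller than $b^{q-1}$ once $M$ is large.

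**A moment bound.** Let $\nu_j=Y_1\cdots Y_j\,\nu$, and let $Z_j$ be its total mass. We claim that
$$\mathbb EZ_K^q\lesssim1. \tag{4.1}$$
By Jensen's inequality,
$$A_j:=\mathbb E\sum_{J\in\mathcal D_{jM}}\nu_j(J)^q\le b^{-j(q-1)}\prod_{i\le j}\mathbb EY_i^q,$$
so $A_j$ decays geometrically. Next,
$$|\operatorname{Cov}(Y_{j+1}(t),Y_{j+1}(t'))|\lesssim(1+2^{jM}|t-t'|)^{-2}\qquad(t,t'\in[0,1]). \tag{4.2}$$
To see this, replace the $z_\ell$ by standard complex Gaussians. In the expansions of the moments, only terms with a repeated prime change. Their total is $\lesssim\sum_{\log\ell>2^{jM}}\ell^{-2}\lesssim4^{-jM}$. For Gaussians, Wick's formula expresses the covariance as a polynomial in $|\mathbb EX_{j+1}(t)\overline{X_{j+1}(t')}|^2$, with bounded coefficients and no constant term. Now (2.2) gives (4.2).

Condition on the variables of $P_{\le jM}$. Then $Z_{j+1}-Z_j=\int(Y_{j+1}-1)\,d\nu_j$ is a trigonometric polynomial of total degree at most $2k$. By hypercontractivity [W], its $L^q$ norm is at most $C_{k,q}$ times its $L^2$ norm. By (4.2), its squared $L^2$ norm is
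$$\lesssim\sum_{J\in\mathcal D_{jM}}\nu_j(J)^2\le Z_j\max_J\nu_j(J).$$
Removing the conditioning and using Cauchy–Schwarz,
$$\mathbb E|Z_{j+1}-Z_j|^q\lesssim(\mathbb EZ_j^q)^{1/2}A_j^{1/2}.$$
Since $\|Z_j\|_q\ge1$, we obtain $\|Z_{j+1}\|_q\le\|Z_j\|_q(1+CA_j^{1/(2q)})$. This proves (4.1).

**Test functions.** Put
$$G_t=\prod_{j\le K}c_j^{-1/2}X_j(t)^k,\qquad F=b^{-K/2}\sum_{t\in T}\varepsilon_tG_t.$$
Khintchine's inequality and (4.1) give $\mathbb E_\varepsilon\|F\|_p^p\lesssim1$. The Dirichlet polynomial $g_t$ corresponding to $G_t$ satisfies
$$g_t(\tfrac12+\sigma+it)=\prod_{j\le K}c_j^{-1/2}\Big(\sum_{P_{((j-1)M,\,jM]}}\ell^{-1-\sigma}\Big)^k .$$
Passing from $\sigma=0$ to $\sigma=2^{-n}$ changes this by a bounded factor, since $\sum_{j\le K}2^{jM-n}\le2$. Its logarithmic derivative in $\sigma$ is at most $-2^{n-M}$. So at $s_t=\frac12+2^{-n}+it$,
$$|g_t'(s_t)|\gtrsim2^n\big((ML)^k/k!\big)^{K/2}e^{o(K)}.$$
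The discs of radius $2^{-n-2}$ about the points $s_t$ are disjoint. Subharmonicity gives
$$[f]_{\tau,r}^r\gtrsim2^{n(\tau r-1)}\sum_{t\in T}|2^{-n}f'(s_t)|^r.$$

Suppose that $[f]_{\tau,r}\lesssim\|f\|_p$ on $\mathcal H^p$. Averaging over the $\varepsilon_t$ yields
$$2^{n(\tau-1/r)}\,b^{K(1/r-1/2)}\big((ML)^k/k!\big)^{K/2}\le e^{o(K)}.$$
Take logarithms and divide by $KML$. Let $K\to\infty$, then $M\to\infty$, and then $\mu\to q^{-\theta}$. Stirling's formula gives
$$\tau\le\frac{1-d}r+\frac{d-\mu+\mu\log\mu}2,\qquad\mu=q^{-\theta}=2\gamma_\theta .$$
Here $\mu\log\mu=-\theta d(1-1/q)=d(2/r_\theta-1)$. Therefore
$$\tau\le\frac{1-d}r+\frac d{r_\theta}-\gamma_\theta .$$
For $r=r_\theta$ this says $\tau\le\kappa_\theta$. For $\theta=\theta_*$ we have $d=1$, and it says $\tau\le\kappa_{\theta_*}$ for every $r$. ∎

## 5. Upper bounds for every $p>0$

### A Jensen inequality

Let $S$ be a finite set of primes. Let $\lambda$ be either Haar measure on $\mathbb T^S$, in which case put $b=1$, or normalized volume on $\mathbb D^S$, in which case put $b=2$. For $a\in\mathbb D^S$ set
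$$\phi_a(u)=\Big(\frac{a_\ell+u_\ell}{1+\bar a_\ell u_\ell}\Big)_\ell,\qquad W_a(z)=\prod_{\ell\in S}\Big(\frac{1-|a_\ell|^2}{|1-\bar a_\ell z_\ell|^2}\Big)^b .$$
The image of $\lambda$ under $\phi_a$ is the probability measure $\mathbb P_a=W_a\lambda$, whose expectation we denote by $\mathbb E_a$. Also
$$W_a(\phi_a(u))=\prod_{\ell\in S}\Big(\frac{|1+\bar a_\ell u_\ell|^2}{1-|a_\ell|^2}\Big)^b. \tag{5.1}$$
Call a set *circular* if it is invariant under $u\mapsto e^{i\vartheta}u$ for all real $\vartheta$.

**Lemma 9.** *Let $B$ be circular with $\lambda(B)>0$, let $A=\phi_a(B)$, and let $\omega$ be a positive function with $\log\omega$ bounded on $A$. For every polynomial $F$ and every $p>0$,*
$$\int_A|F|^p\omega\,d\lambda\ \ge\ \lambda(B)\,\exp\big(\mathbb E_a[\log\omega\mid A]\big)\,|F(a)|^p\prod_{\ell\in S}(1-|a_\ell|^2)^b .$$

*Proof.* The left side equals $\lambda(B)\,\mathbb E_a[\,|F|^p\omega/W_a\mid A]$. By (5.1), the function $h=\log(|F|^p/W_a)\circ\phi_a$ is plurisubharmonic near the closed polydisc. Its mean over each circle $\{e^{i\vartheta}u\}$ is at least $h(0)$, and hence so is its mean over $B$. Now apply Jensen's inequality for the exponential. ∎

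### The upper bounds in Theorem 3

Work on the torus. Let $n$ be large, $R=n^{1/3}$ and $0\le\sigma\le2^{-n}$. Let $S$ contain $P_{\le n}$ and the variables of $F$. Fix $t_0\in[0,2^{-n})$ and let
$$T=\{t_0+j2^{-n}:0\le j<2^n\}.$$
For $t\in T$ put $a=a(t)=w(\frac12+\sigma+it)$, and index $W,\mathbb P,\mathbb E$ by $t$. Define the circular set
$$B_t=\Big\{u:\ \Big|\sum_{P_{\le k}}(\bar a_\ell u_\ell)^j\Big|\le R\ \text{ for }j=1,2\text{ and }0\le k\le n\Big\},$$
and put $A_t=\phi_{a(t)}(B_t)$.

*Step 1: $\lambda(B_t)\ge e^{-CR}$.* Split $P_{\le n}$ into $O(n/R^2)=O(R)$ groups of consecutive primes, each with $\sum|a_\ell|^2\le R^2/8$. Consider the planar walk with steps $\bar a_\ell u_\ell$, and suppose it enters a group at a point $x$ with $|x|\le R/2$.

By Kolmogorov's inequality, with probability at least $1/2$ the walk stays within distance $R/2$ of $x$ throughout the group. This event is invariant under a common rotation of the group's variables. Given the event, the total increment therefore makes an angle at most $\pi/3$ with $-x$ with probability at least $1/3$. In that case the walk leaves the group at a point of modulus at most $R/2$.

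So the conditions with $j=1$ hold with probability at least $6^{-O(R)}$. Since $\sum|a_\ell|^4\le1$, Hoeffding's inequality shows that the conditions with $j=2$ fail with probability $O(ne^{-cR^2})$. This is negligible in comparison.

*Step 2: the overlap.* Let $W_{t,k}$ be the part of the product $W_t$ over $P_{\le k}$. Expanding the logarithm in (5.1) and using (2.1) gives
$$\log W_{t,k}=kL+O(R)\quad\text{on }A_t\qquad(0\le k\le n).$$
Let $t'\in T$ satisfy $2^{-k}\le|t-t'|<2^{1-k}$, and put $a'=a(t')$. The semigroup property of the Poisson kernel and (2.2) give
$$\mathbb E_t\frac{W_{t',n}}{W_{t',k}}=\prod_{P_{(k,n]}}\frac{1-|a_\ell\bar a'_\ell|^2}{|1-a_\ell\bar a'_\ell|^2}\lesssim1 .$$
By Markov's inequality, $\mathbb P_t(A_{t'})\le e^{CR}2^{k-n}$. For each $k\le n$ there are $O(2^{n-k})$ such points $t'$. Hence $\mathcal N=\sum_{t'\in T}\mathbf 1_{A_{t'}}$ satisfies $\mathbb E_t\mathcal N\lesssim ne^{CR}$. With Step 1,
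$$\mathbb E_t[\log\mathcal N\mid A_t]\le\log\frac{\mathbb E_t\mathcal N}{\lambda(B_t)}\lesssim R .$$

*Step 3.* Apply Lemma 9 with $\omega=1/\mathcal N$ and sum over $t\in T$. The integrals add up to at most $\|F\|_p^p$. Integrating over $t_0$ gives
$$\int_0^1|f(\tfrac12+\sigma+it)|^pdt\le e^{CR}\,2^{-n}\prod_{\ell\in S}(1-\ell^{-1-2\sigma})^{-1}\,\|f\|_p^p .$$
For $C_p(N)$ take $\sigma=0$, $2^{n-1}<\log N\le2^n$ and $S=P_{\le n}$. For $K_p(\sigma)$ take $2^{-n-1}<\sigma\le2^{-n}$. In both cases the product is $O(2^n)$, and the upper bounds follow. ∎

### Proof of Theorem 4(a)

Work on the polydisc, so $b=2$. Fix $x\in(\frac12,1]$, $y\in[0,1)$ and an integer $N$. For $I=[j2^{-n},(j+1)2^{-n})\in\mathcal D_n$ with $n\le N$, put
$$s_I=\tfrac12+x2^{-n}+i(j+y)2^{-n},\qquad a_I=w(s_I),\qquad U_I=|I|\,W_{a_I}.$$
By (2.3), we can choose $S$, containing the variables of $F$, so large that for all these intervals
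$$\operatorname{Re}\langle a_I,a_J\rangle=-\log|s_I+\bar s_J-1|+O(1). \tag{5.2}$$
We use the partition of unity $\omega_I=U_I/\sum_JU_J$. Writing $\mathbb E_I=\mathbb E_{a_I}$, we claim that
$$\mathbb E_I\,\omega_I^{-3/16}\lesssim1. \tag{5.3}$$

For fixed real numbers $c_1,c_2,c_3$ and points $a_1,a_2,a_3$ with $|a_{i,\ell}|\le\ell^{-1/2}$,
$$\int\prod_iW_{a_i}^{c_i}\,d\lambda\asymp\exp\Big(2\Big\|\sum_ic_ia_i\Big\|^2-2\sum_ic_i\|a_i\|^2\Big), \tag{5.4}$$
with Euclidean norms. Indeed, in the variable $z_\ell$ the function $\prod_i(1-\bar a_{i,\ell}z_\ell)^{-2c_i}$ has squared $L^2(\mathbb D)$ norm $1+2|\sum_ic_ia_{i,\ell}|^2+O(\ell^{-2})$.

Fix $I\in\mathcal D_n$. For $J\in\mathcal D_{n'}$, let $k=k(J)$ be the largest integer with
$$2^{-k}\ge\max\big(|I|,|J|,|\operatorname{Im}(s_I-s_J)|\big).$$
Then $0\le k\le\min(n,n')$. Let $K\in\mathcal D_k$ contain $I$. By (5.2), the three inner products between $a_I,a_J,a_K$ all have real part $kL+O(1)$. The squared norms are $nL$, $n'L$ and $kL$ respectively, up to $O(1)$. Thus (5.4) gives
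$$\mathbb E_I(U_K/U_I)^{1/4}\asymp2^{(n-k)(\frac14-\frac38)},\qquad\mathbb E_I(U_J/U_K)^{3/4}\asymp2^{-(n'-k)(\frac34+\frac38)}.$$
There are $O(2^{n'-k})$ intervals $J\in\mathcal D_{n'}$ with $k(J)=k$. By subadditivity of $v\mapsto v^{3/4}$,
$$\mathbb E_I\Big(\sum_{k(J)=k}U_J/U_K\Big)^{3/4}\lesssim\sum_{n'\ge k}2^{-(n'-k)/8}\lesssim1.$$
Hölder's inequality with exponents $4/3$ and $4$ now gives
$$\mathbb E_I\Big(\sum_{k(J)=k}U_J/U_I\Big)^{3/16}\lesssim2^{-3(n-k)/32}.$$
Summing over $k\le n$ proves (5.3).

It follows that $\mathbb E_I\log\omega_I\ge-C$. Lemma 9 with $B=\mathbb D^S$ gives $|I|^2|f(s_I)|^p\lesssim\int|F|^p\omega_I\,d\lambda$. Hence
$$\sum_I|I|^2|f(s_I)|^p\lesssim\|f\|_{\mathcal B^p}^p.$$
Integrate over $x$ and $y$, and let $N\to\infty$. ∎

## 6. Lower bounds for $p<2$

The connection between (1.1) and critical multiplicative chaos underlies [H]. We use exponentials whose coefficients decrease linearly from block to block. This is suggested by the $n^{1/3}$ slowdown of branching Brownian motion with decreasing variance [FZ], though no result about branching processes is needed.

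**Proposition 10.** *Let $0<p<2$ and let $n$ be large. Let $T$ be the set of midpoints of the intervals in $\mathcal D_n$. There are entire functions $G_t$, $t\in T$, of level $n+1$ such that*
$$|G_t(w(\tfrac12+\sigma+iu))|\gtrsim1\qquad(0\le\sigma\le2^{-n},\ |u-t|\le2^{-n-1}), \tag{6.1}$$
*and such that $F_n=\sum_{t\in T}\varepsilon_tG_t$ satisfies, for some $c=c(p)>0$,*
$$\mathbb E_\varepsilon\|F_n\|_p^p\le e^{-cn^{1/3}}. \tag{6.2}$$

*Proof.* Let $\beta=2/p-1>0$, and put
$$X_k(t)=\sum_{P_{\le k}}z_\ell\ell^{-1/2+it}-kL,\qquad\xi(t)=\sum_{P_{n+1}}z_\ell\ell^{-1/2+it},$$
$$G_t=\xi(t)\exp\Big(X_n(t)+\frac\beta n\sum_{k=1}^nX_k(t)\Big).$$
At the points in (6.1), we have $X_k(t)=O(1)$ by (2.1), and $\operatorname{Re}\xi(t)\ge e^{-2}\cos(1)\sum_{P_{n+1}}1/\ell\gtrsim1$. This proves (6.1).

*The maximum.* Put $V_k=2\operatorname{Re}X_k$. Then
$$\mathbb Ee^{V_k(t)}\le4^{-k}\exp\Big(\sum_{P_{\le k}}1/\ell\Big)\lesssim2^{-k}.$$
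Let $\mathbb Q_{k,t}$ be the probability measure with density proportional to $e^{V_k(t)}$. Under it the variables $z_\ell\ell^{it}$ are independent, and their laws are invariant under conjugation. Their densities are bounded above and below by positive absolute constants.

In particular, under $\mathbb Q_{k,t}$ the derivative $V_k'(t)$ has mean zero and variance $O(4^k)$. So $\mathbb E[e^{V_k(t)}|V_k'(t)|]\lesssim1$. Since $\sup_{[0,1]}e^{V_k}\le\int_0^1e^{V_k}(1+|V_k'|)\,dt$, the variable $V^*=\max_{1\le k\le n}\sup_{[0,1]}V_k$ satisfies
$$\mathbb Ee^{V^*}\lesssim n. \tag{6.3}$$

*The average distance below the maximum.* Fix $t$ and put
$$\Delta(t)=\frac1n\sum_{k=1}^n\Big(\max_{1\le j\le n}V_j(t)-V_k(t)\Big).$$
Let $h=\lfloor n^{2/3}\rfloor$, and choose $\lfloor n/(2h)\rfloor$ disjoint integer intervals $(i,i+2h]$ in $(0,n]$. For each of them put
$$U_i=\sum_{k=i+1}^{i+h}\big(V_{k+h}(t)-V_k(t)\big).$$
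Since $|V_{k+h}-V_k|\le(\max_jV_j-V_k)+(\max_jV_j-V_{k+h})$, we have $n\Delta(t)\ge\sum_i|U_i|$.

Under $\mathbb Q_{n,t}$ the $U_i$ are independent. Up to an additive constant,
$$U_i=\sum_{j=i+2}^{i+2h}\big(h-|j-i-h-1|\big)\sum_{\ell\in P_j}2\ell^{-1/2}\operatorname{Re}(z_\ell\ell^{it}).$$
This is a sum of independent terms of size $O(h)=o(n)$, with total variance $\asymp h^3\asymp n^2$. By the Berry–Esseen theorem, $\mathbb Q_{n,t}(|U_i|\ge n)\ge c_1>0$, whatever the mean of $U_i$. Each factor $e^{-\beta|U_i|/n}$ thus has expectation at most $1-c_1(1-e^{-\beta})$. There are $\asymp n^{1/3}$ such factors, so
$$\mathbb Ee^{V_n(t)-\beta\Delta(t)}\lesssim2^{-n}e^{-c_2n^{1/3}}. \tag{6.4}$$

*Conclusion.* We have
$$|G_t|^2\le e^{\beta V^*}|\xi(t)|^2e^{V_n(t)-\beta\Delta(t)}.$$
The variable $\xi(t)$ is independent of the $V_k$ and has bounded variance. Since $\beta p/2=1-p/2$, Hölder's inequality gives
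$$\mathbb E_\varepsilon\|F_n\|_p^p\le\mathbb E\Big(\sum_t|G_t|^2\Big)^{p/2}\lesssim(\mathbb Ee^{V^*})^{1-p/2}\Big(\sum_t\mathbb Ee^{V_n(t)-\beta\Delta(t)}\Big)^{p/2}.$$
Now (6.3) and (6.4) prove (6.2). ∎

Write $f_n(s)=F_n(w(s))=\sum a_jj^{-s}$. This series converges absolutely everywhere. By (6.1),
$$\mathbb E_\varepsilon|f_n(\tfrac12+\sigma+iu)|^p\gtrsim1\qquad(0\le\sigma\le2^{-n},\ 0\le u\le1). \tag{6.5}$$

**The lower bounds in Theorem 3.** Comparing (6.5) with (6.2) gives $K_p(\sigma)\gtrsim e^{cn^{1/3}}$ for $2^{-n-1}<\sigma\le2^{-n}$.

For $C_p(N)$, choose $n$ with $4^n\le\log N<4^{n+1}$, and put $\eta=2^{-n}$. After the substitution $z_\ell\mapsto\ell^\eta z_\ell$, the linear forms defining $G_t$ still have coefficients $O(\ell^{-1/2})$. Hence, for every choice of the $\varepsilon_t$,
$$\sum_j|a_j|^2j^{2\eta}\le e^{Cn},\qquad\text{and so}\qquad\sum_{j>N}|a_j|^2\le e^{Cn-2^{n+1}}.$$
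By (1.1) for $p=2$ and Hölder's inequality, the tail $j>N$ is negligible both in $\mathcal H^p$ and in $L^p(\frac12+i[0,1])$. Applying (6.2) and (6.5) with $\sigma=0$ to the truncated series gives $C_p(N)\gtrsim e^{cn^{1/3}}$. Since $n\asymp\log\log N$, Theorem 3 is proved. ∎

**Proof of Theorem 4(b).** For $\alpha'>\alpha$, integrate the inequality
$$\int_0^1|f(\tfrac12+\sigma+it)|^pdt\le K_p(\sigma/2)\,\|f(\sigma/2+\cdot)\|_p^p$$
against $\sigma^{\alpha'}d\sigma$. Section 5 gives $K_p(\sigma/2)\lesssim\sigma^{\alpha-\alpha'}$ for small $\sigma$ and every $p$, and (2.4) covers the remaining $\sigma$.

For $\alpha'=\alpha$ and $p\ge2$, apply (1.1) to $f(\sigma+\cdot)$ and integrate.

For $\alpha'=\alpha$ and $p<2$, test on $f_n$. By (6.5), the left side has expectation $\gtrsim2^{-n(\alpha+1)}$. By (2.5) and (6.2), the right side has expectation $\lesssim2^{-n(\alpha+1)}e^{-cn^{1/3}}$. So the inequality fails. ∎

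## 7. Proof of Theorem 5

**(a)** Let
$$\Lambda=\{\tfrac12+2^{-n}+ijn^22^{-n}:\ n\ge5,\ 0\le j\le2^n/n^2\}.$$
This is a bounded Blaschke sequence, since $\sum_n2^{-n}(2^n/n^2+1)<\infty$.

Suppose that $f\in\mathcal H^p$, with $p>2$, vanishes on $\Lambda$. Integrate $f'$ vertically from the zeros and use (3.4), which by density gives $\|f'(\frac12+\sigma+i\,\cdot)\|_{L^1(0,1)}\lesssim\sigma^{\kappa-1}\|f\|_p$. We obtain
$$\int_0^1|f(\tfrac12+2^{-n}+it)|\,dt\le n^22^{-n}\int_0^1|f'(\tfrac12+2^{-n}+it)|\,dt\lesssim n^22^{-\kappa n}\|f\|_p\to0 .$$
Since $f\in\mathcal H^2$, the function $f(s)/s$ belongs to the classical space $H^2$ of the half-plane [HLS]. Its boundary values vanish almost everywhere on an interval, so $f=0$.

**(b)** Take the functions $f_n$ of Section 6 with independent random coefficients, and put
$$f=\varepsilon_0+\sum_{n\ge n_0}nf_n.$$
By (6.2) and the Borel–Cantelli lemma, the series converges in $\mathcal H^p$ almost surely.

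For fixed $a,b\in\mathbb C$ we have $|a+\varepsilon b|\ge|b||\sin\vartheta|$ with $\vartheta$ uniformly distributed. So $\mathbb E_\varepsilon\log^-|a+\varepsilon b|\lesssim1$ whenever $|b|\gtrsim1$, uniformly in $a$. Averaging over $\varepsilon_0$ gives
$$\mathbb E_\varepsilon\log^-|f(s)|\lesssim1\qquad(\operatorname{Re}s>\tfrac12).$$
Averaging over a suitable $\varepsilon_t$ in $f_n$ and using (6.1) gives
$$\mathbb E_\varepsilon\log^-|f(s)/n|\lesssim1\qquad(s\in E_n:=\tfrac12+2^{-n}+i[0,1]).$$

Let $\Omega_n$ be the open unit square with left side $E_n$, and let $\omega_n$ be its harmonic measure at $s_0=1+i/2$. Since $\omega_n(E_n)\ge c>0$,
$$\int\log|f|\,d\omega_n\ge c\log n-Y_n,\qquad\text{where }Y_n\ge0\text{ and }\mathbb E_\varepsilon Y_n\lesssim1 .$$
Almost surely $f(s_0)\ne0$ and, by Fatou's lemma, $\liminf Y_n<\infty$. Fix such an $f$. By the Poisson–Jensen formula, the sums $\sum_\rho g_{\Omega_n}(s_0,\rho)$ of the Green function over the zeros $\rho\in\Omega_n$ are unbounded in $n$.

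Each $g_{\Omega_n}$ is dominated by the Green function of the half-plane, which is $O(\operatorname{Re}\rho-\frac12)$ away from $s_0$. Hence $\sum(\operatorname{Re}\rho-\frac12)=\infty$ over the zeros of $f$ in the bounded set $\bigcup_n\Omega_n$. ∎

## References

[AM] V. Allu and D. K. Mondal, *Local Nevanlinna embedding for Hardy space of Dirichlet series below critical exponent*, arXiv:2610.25002.

[Ba] F. Bayart, *Hardy spaces of Dirichlet series and their composition operators*, Monatsh. Math. 136 (2002).

[BB] F. Bayart and O. F. Brevig, *Composition operators and embedding theorems for some function spaces of Dirichlet series*, Math. Z. 293 (2019).

[BL] M. Bailleul and P. Lefèvre, *Some Banach spaces of Dirichlet series*, arXiv:1311.3845.

[C+] B. Chen, X. Fang, F. Guo, S. Hou, Y. Shao and Q. Zhou, *The local embedding problem for Hardy spaces of Dirichlet series*, arXiv:2609.11560.

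[CG] B. Cole and T. Gamelin, *Representing measures and Hardy spaces for the infinite polydisk algebra*, Proc. London Math. Soc. 53 (1986).

[F1] K. Ford, *The distribution of integers with a divisor in a given interval*, Ann. of Math. 168 (2008).

[F2] K. Ford, *Extremal properties of product sets*, Proc. Steklov Inst. Math. 303 (2018).

[FZ] M. Fang and O. Zeitouni, *Slowdown for time inhomogeneous branching Brownian motion*, J. Stat. Phys. 149 (2012).

[H] A. J. Harper, *Moments of random multiplicative functions, I*, Forum Math. Pi 8 (2020).

[HLS] H. Hedenmalm, P. Lindqvist and K. Seip, *A Hilbert space of Dirichlet series and systems of dilated functions in $L^2(0,1)$*, Duke Math. J. 86 (1997).

[K] D. Koukoulopoulos, *Localized factorizations of integers*, Proc. London Math. Soc. 101 (2010).

[KP] J.-P. Kahane and J. Peyrière, *Sur certaines martingales de Benoit Mandelbrot*, Adv. Math. 22 (1976).

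[O] J.-F. Olsen, *Local properties of Hilbert spaces of Dirichlet series*, J. Funct. Anal. 261 (2011).

[S] K. Seip, *Zeros of functions in Hilbert spaces of Dirichlet series*, Math. Z. 274 (2013).

[SS] E. Saksman and K. Seip, *Some open questions in analysis for Dirichlet series*, arXiv:1601.01616.

[W] F. Weissler, *Logarithmic Sobolev inequalities and hypercontractive estimates on the circle*, J. Funct. Anal. 37 (1980).
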